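\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Ques}{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[K-moduli and Ricci pinching]
{K-moduli and a Ricci pinching theorem for Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact K\"ahler $n$-fold with $\Ric(\omega)\ge\omega$, the mean
order of vanishing of the class $[\omega]/2\pi$ at a very general point
is at most $n$. We prove that if it is close enough to $n$, then the
manifold is a Hermitian symmetric space. The same gap holds uniformly
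for all K-semistable $\mathbb Q$-Fano varieties of dimension $n$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we use the local structure of the K-moduli of Fano
varieties to prove rigidity theorems under a lower bound of the Ricci
curvature. We work over $\mathbb C$.

Let $L$ be an ample class on a projective variety $X$ of dimension $n$.
For a smooth point $x$, let $E_x$ be the exceptional divisor of the blow
up of $x$. We set
\[
s_L(x):=\frac1{L^n}\int_0^\infty\vol(L-tE_x)\,dt,
\qquad
\sigma(X,L):=\inf_x s_L(x),
\]
and $\sigma(X):=\sigma(X,-K_X)$ if $X$ is Fano. For a line bundle $L$,
the number $\sigma(X,L)$ is the limit, as $k\to\infty$, of $1/k$ times
the average vanishing order of $H^0(X,kL)$ at a very general point.

Every K-semistable $\mathbb Q$-Fano variety satisfies $\sigma(X)\le n$.
This is the inequality from which K.~Fujita \cite{Fuj1} deduced the
bound $(-K_X)^n\le(n+1)^n$, by means of the general estimate
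\begin{equation}\label{fujita}
\sigma(X,L)\ge\tfrac{n}{n+1}(L^n)^{1/n}.
\end{equation}
We determine the varieties for which $\sigma(X)\le n$ is sharp or nearly
sharp. Throughout, a \emph{Hermitian symmetric space} is of compact
type, and may be reducible.

\begin{Thm}[Algebro-geometric statement]\label{AG}
For every $n$ there is $\varepsilon_n>0$ with the following property.
Let $X$ be a K-semistable $\mathbb Q$-Fano variety of dimension $n$.
If $X$ is a Hermitian symmetric space, then $\sigma(X)=n$. Otherwise
$\sigma(X)\le n-\varepsilon_n$.
\end{Thm}

No bound on the volume or on the singularities is assumed, so these
varieties do not form a bounded family. In the differential geometric
version, the K\"ahler class is arbitrary and no Einstein condition is
imposed.

\begin{Thm}[Differential geometric statement]\label{DG}
For every $n$ there is $\varepsilon'_n>0$ with the following property.
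Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with
$\Ric(\omega)\ge\omega$, and put $L=[\omega]/2\pi$.
\begin{enumerate}
\item We have $\sigma(X,L)\le n$. Equality holds if and only if $X$ is a
Hermitian symmetric space and $\omega$ is a symmetric metric with
$\Ric(\omega)=\omega$.
\item If $\sigma(X,L)>n-\varepsilon'_n$, then $X$ is biholomorphic to a
Hermitian symmetric space.
\end{enumerate}
\end{Thm}

The closest earlier results concern the volume. Fujita \cite{Fuj1} and
Y.~Liu \cite{Liu} proved that $\mathbb P^n$ is the only K-semistable
$\mathbb Q$-Fano variety of volume $(n+1)^n$. K.~Zhang extended the
smooth case to K\"ahler manifolds with $\Ric(\omega)\ge\omega$, and Liu's
appendix to that paper treats almost maximal volume \cite{Zha}. The
sharp volume gap is the subject of the recent work of Li--Miao--Zhang
\cite{LMZ}. By \eqref{fujita}, almost maximal volume implies the
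hypothesis of Theorem~\ref{DG}(2). Our hypothesis is much weaker, and it
singles out all Hermitian symmetric spaces at once. On the other hand,
our constants are not effective.

The classical characterisations of these spaces need more than the Ricci
tensor. Mok \cite{Mok} assumes nonnegative bisectional curvature, and
Hwang--Mok \cite{HM} start from a reductive $G$-structure. In our
situation no vector field or tensor is given in advance. The symmetry
comes from the following result, which also covers the flag varieties
that are not symmetric. A prime divisor $E$ over a K-semistable $X$ is
called \emph{critical} if its log discrepancy equals its mean order of
vanishing $S_{-K_X}(E)$.

\begin{Thm}\label{crit.rough}
Let $X$ be a K-semistable $\mathbb Q$-Fano variety. The closed points
which are centres of critical divisors form a Zariski closed subset of
$X$. This subset is the whole of $X$ if and only if $X$ is a rational
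homogeneous space.
\end{Thm}

The proof of Theorem~\ref{crit.rough} rests on the local GIT picture of
K-moduli. For smoothable varieties this is due to Odaka \cite{Oda} and
Li--Wang--Xu \cite{LWX1}, and it is now available in general (see
\cite{Xu}). Three further steps lead to Theorems~\ref{AG} and~\ref{DG}.
\begin{itemize}
\item A lower bound for the volume in terms of $\sigma$. It uses the
differentiation technique of Ein--K\"uchle--Lazarsfeld \cite{EKL}, in
the manner of Nakamaye \cite{Nak}.
\item An ascending chain condition for $\sigma$ in families. It uses the
proof of Fujita approximation by multiplier ideals \cite{Laz}. Related
uniform estimates in families are in Blum--Liu \cite{BL}.
\item An inequality which bounds the distance from $L$ to $-K_X$ by
$n-\sigma(X,L)$. The idea of comparing vanishing orders with slopes of
the tangent bundle appears, for instance, in Ran--Clemens \cite{RC}.
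\end{itemize}
These are rigidity results. They do not settle the existence problems
for explicit families raised in \cite[Question 1]{Oda}. In particular,
we do not prove the conjecture, recalled in \cite{CDD}, that all smooth
Fano complete intersections are K\"ahler--Einstein.

\section{Precise formulation}

Let $X$ be a projective klt variety of dimension $n$, let $L$ be an ample
$\mathbb R$-class, and let $E$ be a prime divisor over $X$ with log
discrepancy $A(E)$. We omit pullbacks from the notation and put
\[
S_L(E):=\frac1{L^n}\int_0^\infty\vol(L-tE)\,dt,\qquad
\delta(L):=\inf_E\frac{A(E)}{S_L(E)}.
\]
Thus $s_L(x)=S_L(E_x)$, and $A(E_x)=n$.

Suppose that $L$ is a $\mathbb Q$-line bundle. For sufficiently divisible
$k$, put $N_k=h^0(X,kL)$, and let $F^j_E\subset H^0(X,kL)$ be the space
of sections with $\ord_E\ge j$. By \cite{BJ},
\begin{equation}\label{limit}
S_L(E)=\lim_{k\to\infty}\frac1{kN_k}\sum_{j\ge1}\dim F^j_E,
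\end{equation}
and $F_E^j=0$ for $j>k(n+1)S_L(E)$. Each $\dim F^j_{E_x}$ is upper
semicontinuous in $x$. Hence $\sigma(X,L)=s_L(x)$ for very general $x$.

We shall use the following known results.

\begin{Thm}[{\cite{Fuj2}, \cite{Li}, \cite[Theorem 4.1]{BX},
\cite[Lemma 3.1]{LWX2}}]\label{val}
A $\mathbb Q$-Fano variety $X$ is K-semistable if and only if
$\delta(-K_X)\ge1$. Suppose that this holds.

If $A(E)=S_{-K_X}(E)$, then the filtration defined by $\ord_E$ on the
anticanonical ring is, up to a shift, the filtration of a special test
configuration with K-semistable central fibre. Conversely, every
nontrivial special test configuration with K-semistable central fibre
arises in this way from a positive multiple of such an $\ord_E$.
\end{Thm}

\begin{Thm}[{\cite{Jia}, \cite{BX}, \cite{ABHX}, \cite{BLX}; see
\cite{Xu}}]\label{moduli}
For $c>0$, the K-semistable $\mathbb Q$-Fano varieties of dimension $n$
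and volume at least $c$ form an Artin stack of finite type. It has a good
moduli space, whose points correspond to the K-polystable members.
\end{Thm}

\begin{Thm}[{\cite{KMM}, \cite{BLX}}]\label{finite}
On Fano manifolds of dimension $n$, the invariant
$\min\{\delta(-K_X),1\}$ takes only finitely many values.
\end{Thm}

\begin{Thm}[{\cite{BBJ}; see also \cite{Zha}}]\label{ricci}
Let $L$ be an ample $\mathbb Q$-line bundle on a projective manifold.
If $2\pi c_1(L)$ contains a K\"ahler form $\omega$ with
$\Ric(\omega)\ge\omega$, then $\delta(L)\ge1$.
\end{Thm}

\begin{Def}
For a K-semistable $\mathbb Q$-Fano variety $X$, we denote by $\Sigma(X)$
the set of closed points $x\in X$ for which there is a prime divisor $E$
over $X$ with centre $\{x\}$ and $A(E)=S_{-K_X}(E)$.
\end{Def}

Theorem~\ref{AG} follows at once from the next statement.

\begin{Thm}[Refined statement]\label{main}
Let $X$ range over all K-semistable $\mathbb Q$-Fano varieties of
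dimension $n$.
\begin{enumerate}
\item We have $\sigma(X)\le n$, with equality if and only if $X$ is a
Hermitian symmetric space.
\item The values of $\sigma(X)$ lying in $(n-1,n]$ contain no infinite
strictly increasing sequence.
\end{enumerate}
\end{Thm}

\section{Proof of the main theorems}

\subsection{The slice over a point of K-moduli}\label{slice}

Fix a K-semistable $\mathbb Q$-Fano variety $X$ of dimension $n\ge1$.
Choose $m$ such that $-mK$ is very ample on all K-semistable
$\mathbb Q$-Fano varieties with the same dimension and volume. Put
$V=H^0(X,-mK_X)^*$ and $H=\mathrm{GL}(V)$. Let $Z$ be the locally closed
subscheme of the Hilbert scheme of $\mathbb P(V)$ which parametrises such
varieties, embedded by the complete system $|-mK|$. Here $\mathbb P(V)$
is the space of lines in $V$.

The stack $[Z/\mathrm{PGL}(V)]$ is open and closed in the K-moduli stack.
So the morphism from $Z$ to the good moduli space is affine. Its reduced
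fibre $Z_0$ through $[X]$ is therefore an affine $H$-scheme with a unique
closed orbit $H\cdot[X_0]$, where $X_0$ is the K-polystable degeneration
of $X$. The stabiliser $G\subset H$ of $[X_0]$ is reductive, and we write
$G^\circ$ for its identity component.

By Luna's theorem \cite{Lun}, we have $Z_0\simeq H\times^GW$. Here
$W\subset Z_0$ is a closed $G$-stable subscheme in which $\{[X_0]\}$ is
the only closed $G$-orbit. Let $\rho\colon Z_0\to H/G$ be the projection,
so that $W=\rho^{-1}(eG)$. After moving $X$ by an element of $H$, we
assume that $[X]\in W$.

For a one parameter subgroup $\lambda$ of $H$, let $V_{\max}(\lambda)$ be
the weight space of $V$ with the largest weight. The parabolic subgroup
\[
P_H(\lambda)=\{h\in H\mid \lim_{t\to0}\lambda(t)h\lambda(t)^{-1}
\text{ exists}\}
\]
preserves the weight filtration $V_{\ge a}$, and in particular it
preserves $V_{\max}(\lambda)$.

\begin{Lem}\label{oneps}
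A point $x\in\mathbb P(V)$ belongs to $\Sigma(X)$ if and only if there is
a one parameter subgroup $\lambda$ of $G$ such that
$\lim_{t\to0}\lambda(t)[X]$ exists in $W$ and $V_{\max}(\lambda)$ is the
line $x$. If a critical divisor $E$ with centre $\{x\}$ is given, then
$\lambda$ can be chosen so that its weight spaces split the filtration
$F^\bullet_E$ of $V^*$, with weight $j$ on $F^j_E/F^{j+1}_E$.
\end{Lem}

\begin{proof}
Let $E$ be critical with centre $\{x\}$. Choose a basis $(s_i)$ of $V^*$
compatible with $F_E^\bullet$, and put $j_i=\ord_E(s_i)$. Let
$\lambda_1(t)$ act on the dual basis of $V$ by $t^{-j_i}$. The special
test configuration of Theorem~\ref{val} is embedded by the sections
$t^{-j_i}s_i$, since $-mK$ is very ample on its central fibre. Hence
$\lim_{t\to0}\lambda_1(t)[X]$ exists in $Z$, and so in the closed
invariant subset $Z_0$. The space $F^1_E$ consists of the sections
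vanishing at $x$, so $V_{\max}(\lambda_1)=x$.

Applying $\rho$, we see that $\lambda_1(t)eG$ has a limit in the affine
variety $H/G$. If the limit of a point under a one parameter subgroup
stays in the same orbit, then it is a translate of the point by the
unipotent radical of the associated parabolic subgroup
\cite[Theorem 3.3]{BMRT}. So this limit is $uG$ for some
$u\in R_u(P_H(\lambda_1))$. The limit is fixed by $\lambda_1$, so
$\lambda:=u^{-1}\lambda_1u$ takes values in $G$. It defines the same
filtration of $V$ as $\lambda_1$. Moreover
\[
\lambda(t)[X]=u^{-1}\cdot\bigl(\lambda_1(t)u\lambda_1(t)^{-1}\bigr)
\cdot\lambda_1(t)[X]
\]
has a limit, which lies in $W$ because $W$ is closed and $G$-stable.

Conversely, let $\lambda$ be as in the statement. The closure of the
family $\lambda(t)X$ is a special test configuration with K-semistable
central fibre. Its filtration on $V^*$ is the weight filtration of
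$\lambda$, which is nontrivial. By Theorem~\ref{val}, it comes from a
critical divisor $E$, and $F^1_E=V_{\max}(\lambda)^\perp$. So the linear
span of the centre of $E$ is the single point $x$.
\end{proof}

\subsection{Critical points and homogeneity}

\begin{Thm}\label{crit}
In the setting of subsection~\ref{slice}, the set $\Sigma(X)$ is Zariski
closed. It is contained in a finite union of projective
$G^\circ$-orbits, all of which lie in $X_0$.
\end{Thm}

\begin{proof}
Embed $W$ equivariantly as a closed subscheme of a finite dimensional
$G$-module $U$, and fix a maximal torus of $G^\circ$. To a cocharacter
$\mu$ of this torus we attach the triple
\[
\bigl(P(\mu),\ U_{\ge0}(\mu),\ V_{\max}(\mu)\bigr).
\]
Here $P(\mu)=G^\circ\cap P_H(\mu)$ is parabolic in $G^\circ$, and
$U_{\ge0}(\mu)$ is the sum of the weight spaces of nonnegative weight.
Both subspaces are $P(\mu)$-stable, and only finitely many triples occur.

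Suppose that $V_{\max}(\mu)$ is a line $x_\mu$. The orbit
$O_\mu=G^\circ x_\mu$ is projective, being the image of $G^\circ/P(\mu)$.
Let $\Sigma_\mu\subset O_\mu$ be the image of the closed set
\[
\{gP(\mu)\in G^\circ/P(\mu)\mid g^{-1}[X]\in U_{\ge0}(\mu)\}.
\]
Every one parameter subgroup of $G$ is conjugate under $G^\circ$ to some
$\mu$. So Lemma~\ref{oneps} gives $\Sigma(X)=\bigcup_\mu\Sigma_\mu$, a
finite union of closed sets.

It remains to show that $O_\mu\subset X_0$ whenever
$\Sigma_\mu\ne\emptyset$. The set of those $[X']\in W$ for which $X'$
meets $O_\mu$ is closed, since $O_\mu$ is projective. It is
$G^\circ$-stable and contains $[X]$. The $G$-fixed point $[X_0]$ lies in
the closure of $G\cdot[X]$, and hence in that of $G^\circ\cdot[X]$.
Therefore $X_0$ meets $O_\mu$. Since $X_0$ is $G^\circ$-stable, it
contains $O_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit.rough}]
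Closedness has just been proved. Suppose that $\Sigma(X)=X$. As $X$ is
irreducible, we have $X\subset O_\mu\subset X_0$ for some $\mu$. Both $X$
and $X_0$ are irreducible of dimension $n$, so
\begin{equation}\label{equal}
X=O_\mu=X_0.
\end{equation}
Thus $X$ is rational homogeneous.

Conversely, let $X$ be homogeneous under a semisimple group, and let
$x\in X$. The stabiliser of $x$ is parabolic. So there are a one
parameter subgroup $\lambda$ fixing $x$, and coordinates $z_1,\dots,z_n$
on the big cell centred at $x$, which have positive weights
$a_1,\dots,a_n$. The monomial valuation $v$ with these weights is a
multiple of some $\ord_E$, and its log discrepancy is $a=\sum a_i$.
Write an eigenvector of $\lambda$ in $H^0(X,-kK_X)$ as
$s=f(z)(\partial_1\wedge\dots\wedge\partial_n)^k$. Then $f$ is weighted
homogeneous, and the weight of $s$ is $v(s)-ka$. The weights in a
representation of a semisimple group sum to zero. By \eqref{limit},
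$E$ is critical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
By Theorem~\ref{val}, we have $s_{-K_X}(x)\le A(E_x)=n$ at every smooth
point $x$. If $X$ is Hermitian symmetric, the centre of the compact
isotropy group at $x$ contains a circle acting on $T_xX$ by homotheties.
So in the preceding proof we may take all the $a_i$ equal. Then $E=E_x$,
and $\sigma(X)=n$.

Suppose conversely that $\sigma(X)=n$. Then $E_x$ is critical for every
smooth point $x$. Since $\Sigma(X)$ is closed, it equals $X$, and
\eqref{equal} holds. In particular $X$ is smooth and $G^\circ$ acts
transitively on it. Take $x\in X$, and let $\lambda$ be the subgroup
attached to $E_x$ by Lemma~\ref{oneps}. It acts on $X$, fixes $x$, and
has weight one on
\[
T_x^*X=(F^1_{E_x}/F^2_{E_x})\otimes(F^0_{E_x}/F^1_{E_x})^*.
\]
Choose a maximal compact subgroup $K\subset G^\circ$ containing
$\lambda(S^1)$. It acts transitively on the projective orbit $X$. For a
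$K$-invariant K\"ahler metric, $\lambda(-1)$ is a holomorphic isometry
whose differential at $x$ is $-\mathrm{id}$. By transitivity there is
such an isometry at every point. So the Fano manifold $X$ is a Hermitian
symmetric space.
\end{proof}

\subsection{A lower bound for the volume}

\begin{Prop}\label{volume}
Let $X$ be a projective klt variety of dimension $n$, and let $L$ be an
ample $\mathbb Q$-line bundle with $\delta(L)\ge1$. Then
\[
\sigma(X,L)\le n-1+(L^n)^{1/n}.
\]
\end{Prop}

\begin{proof}
For $n=1$ we have $\sigma(X,L)=\frac12\deg L$. Let $n\ge2$ and fix
$\eta>(L^n)^{1/n}$. The Seshadri constant of $L$ at a smooth point $x$ is
at most $(L^n)^{1/n}$. So there is an integral curve $C\ni x$ with
$L\cdot C<\eta\mult_xC$. The Hilbert scheme has countably many
components. As in \cite{EKL}, we therefore find a smooth affine variety
$B$, a dominant morphism $g\colon B\to X_{\rm reg}$, and an irreducible
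family of integral curves $\mathcal C\subset X\times B$ with
\[
g(b)\in C_b,\qquad L\cdot C_b<\eta\mult_{g(b)}C_b .
\]
The family $\mathcal C$ contains the graph $\Gamma$ of $g$, so it
dominates $X$.

Fix $k$ and $j$. After shrinking $B$, the spaces
$F^j_{E_{g(b)}}\subset H^0(X,kL)$ form a trivial subbundle. Let
$s\in H^0(X,kL)\otimes\mathcal O(B)$ be a member of a frame. Then
$\mult_\Gamma s\ge j$. Put $q=\mult_{\mathcal C}s$.

Since $\mathcal C$ dominates $X$, the restriction of $s$ to
$\{y\}\times B$ has multiplicity $q$ at $b$, for general
$(y,b)\in\mathcal C$ (see \cite[\S2]{EKL}). Hence there is a differential
operator $D$ of order $q$ on $B$ such that
$Ds\in H^0(X,kL)\otimes\mathcal O(B)$ does not vanish identically on
$\mathcal C$. We have $\mult_\Gamma Ds\ge j-q$. Restricting to a general
$C_b$, we get
\[
kL\cdot C_b\ge(j-q)\mult_{g(b)}C_b ,
\]
and so $q\ge j-k\eta$.

Now take $b$ very general, so that this applies for all $k$ and $j$. Put
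$x=g(b)$, and let $E$ be the divisor computing the order of vanishing
along $C_b$. We have shown that
$F^j_{E_x}\subset F_E^{\,j-\lceil k\eta\rceil}$. By \eqref{limit},
$s_L(x)\le S_L(E)+\eta$. The variety $X$ is smooth at the generic point
of $C_b$, so $S_L(E)\le A(E)=n-1$. Finally let $\eta\to(L^n)^{1/n}$.
\end{proof}

\subsection{The ascending chain condition}

\begin{Prop}\label{acc}
Let $\mathcal X\to B$ be a $\mathbb Q$-Gorenstein flat family of
$\mathbb Q$-Fano varieties over a scheme of finite type. Then there is no
sequence of closed points $b_i\in B$ with $\sigma(X_{b_i})$ strictly
increasing.
\end{Prop}

\begin{proof}
Suppose that there is one. Replace $B$ by a minimal closed subset
containing infinitely many $b_i$, and pass to that subsequence. Then $B$
is a variety, and every nonempty open subset contains all but finitely
many $b_i$.

Let $T$ be the smooth locus of $\mathcal X\to B$, which is irreducible.
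For $z=(b,x)\in T$, put $s(z)=s_{-K_{X_b}}(x)$. For divisible $k$, the
spaces $H^0(X_b,-kK_{X_b})$ form a vector bundle by Kawamata--Viehweg
vanishing. By \eqref{limit} and semicontinuity, $s$ has a constant value
$s_0$ at very general points, and $s\ge s_0$ everywhere. We claim:
\begin{equation}\label{usc}
\text{for every $\epsilon>0$, we have $s<s_0+\epsilon$ on a dense open
subset of $T$.}
\end{equation}
This gives a contradiction. Indeed
$s_0\le\sigma(X_{b_1})<\sigma(X_{b_2})$, so $s<\sigma(X_{b_2})$ on a dense
open subset of $T$. This subset meets $X_{b_i}$ for some $i>2$, and then
$\sigma(X_{b_i})<\sigma(X_{b_2})$.

To prove \eqref{usc}, shrink $T$ so that there is a smooth projective
family $Y\to T$ whose fibre over $(b,x)$ is a resolution of the blow up
of $X_b$ at $x$. Let $L$ be the pullback of the anticanonical class, and
let $E$ be the divisor restricting to $E_x$. Choose a relatively very
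ample $A$ such that $R=K_{Y/T}+(n+1)A$ is also relatively very ample.

Fix $\epsilon>0$ and a rational $t\ge0$, and put $D=L-tE$. Let $v(t)$ be
the value of $\vol(D_z)$ at very general $z$. By continuity of the
volume, there is $k$ such that $kD$ is integral and
\[
\vol(D_z+R_z/k)\le v(t)+\epsilon\quad\text{for very general }z.
\]
Let $\mathfrak b_z$ be the base ideal of $|kD_z+R_z|$. Let $M(z)$ be the
top self-intersection number of the moving part of this system on a
resolution of $\mathfrak b_z$, with $M(z)=0$ if the system is empty. By
generic base change and generic flatness, $M$ is constant on a dense open
set $T'\subset T$. Evaluating at a very general point gives
$M\le k^n(v(t)+\epsilon)$ on $T'$.

Let $z\in T'$ be a point where $D_z$ is big, and let
$\mathcal J=\mathcal J(\|kD_z\|)$ be the asymptotic multiplier ideal.
The sheaf $\mathcal O(kD_z+R_z)\otimes\mathcal J$ is globally generated,
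so $\mathcal J\subset\mathfrak b_z$. By subadditivity, the base ideal of
$|lkD_z|$ is contained in $\mathcal J^l$ for every $l\ge1$. For both
facts, see \cite[\S11.2]{Laz}. Multiplication by the $l$-th power of a
nonzero section of $R_z$ thus gives an injection
\[
H^0(lkD_z)\hookrightarrow
H^0\bigl(\mathcal O(l(kD_z+R_z))\otimes\mathfrak b_z^l\bigr).
\]
Letting $l\to\infty$, we get $\vol(kD_z)\le M(z)$. Hence
$\vol(D_z)\le v(t)+\epsilon$ for all $z\in T'$. This is trivial at the
points where $D_z$ is not big.

Choose $t_1$ with $(L-t_1E)\cdot A^{n-1}<0$ on the fibres. Then
$\vol(L_z-tE_z)$ vanishes for $t\ge t_1$, and it is nonincreasing in $t$.
Apply the last estimate at the finitely many points of a fine rational
partition of $[0,t_1]$, and bound the integral defining $s(z)$ by the
upper Riemann sum. As $L_z^n$ is constant, this proves \eqref{usc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
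Suppose that $n-1<\sigma(X_1)<\sigma(X_2)<\cdots$.
Proposition~\ref{volume} gives
\[
(-K_{X_i})^n\ge(\sigma(X_1)-n+1)^n>0.
\]
By Theorem~\ref{moduli}, all the $X_i$ are fibres of one
$\mathbb Q$-Gorenstein family over a scheme of finite type. This
contradicts Proposition~\ref{acc}.
\end{proof}

\subsection{From a Ricci lower bound to K-semistability}

A compact K\"ahler manifold with $\Ric(\omega)\ge\omega$ is Fano. So
$L=[\omega]/2\pi$ is an ample $\mathbb R$-class, and $-K_X-L$ is nef.

We first record a comparison. Let $L_1,L_2$ be ample classes such that
$L_2-L_1$ and $(1+\eta)L_1-L_2$ are pseudoeffective, where $\eta\ge0$.
Monotonicity and homogeneity of the volume give, for every $E$,
\begin{equation}\label{compare}
(1+\eta)^{-n}S_{L_1}(E)\le S_{L_2}(E)\le(1+\eta)^{n+1}S_{L_1}(E).
\end{equation}
In particular $\sigma(X,\cdot)$ is continuous on the ample cone.

\begin{Prop}\label{defect}
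Let $(X,\omega)$ and $L$ be as in Theorem~\ref{DG}. Put $\tau=n(n+1)$ and
$C_n=4\,n!\,\tau^{n-1}$. Then
\[
0\le(-K_X-L)\cdot L^{n-1}\le C_n\bigl(n-\sigma(X,L)\bigr).
\]
\end{Prop}

\begin{proof}
Approximate $\omega$ smoothly by K\"ahler forms with rational $L$, and
multiply them by suitable rational constants tending to $1$ from below.
We obtain forms which still satisfy $\Ric(\omega)\ge\omega$. So by
continuity we may assume that $L$ is rational.

We measure degrees against $L^{n-1}$, and put
$d=(-K_X-L)\cdot L^{n-1}\ge0$. Let $\mu_1\le\dots\le\mu_n$ be the
Harder--Narasimhan slopes of $T_X$, repeated according to the ranks. The
mean curvature of $T_X$ is the Ricci endomorphism, which is at least the
identity. Curvature increases in quotients, so the Chern--Weil formula
for torsion free quotients \cite[Chapter V]{Kob} gives $\mu_1\ge L^n/n$.
Also $\sum\mu_i=-K_X\cdot L^{n-1}=L^n+d$. Hence
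\begin{equation}\label{slopes}
\mu_i\ge\frac{L^n}{n}\quad\text{for all }i,\qquad
\mu_n\ge\frac{L^n+d}{n}.
\end{equation}

For divisible $k$, let $\mathcal F^j\subset H^0(X,kL)\otimes\mathcal O_X$
be the kernel of the evaluation map to the bundle of $(j-1)$-jets of
$kL$. The quotient $\mathcal G_j=\mathcal F^j/\mathcal F^{j+1}$ injects
into $\mathrm{Sym}^j\Omega_X\otimes\mathcal O(kL)$. Its rank is
\[
r_j=\dim F^j_{E_x}/F^{j+1}_{E_x}\qquad(x\text{ general}).
\]
By Theorem~\ref{ricci} we have $s_L(x)\le n$. So $\mathcal F^j=0$ for
$j>\tau k$. The $\mathcal G_j$ are the graded pieces of a trivial bundle,
and therefore $\sum_j\deg\mathcal G_j=0$.

In characteristic zero, tensor products and symmetric powers preserve
slope semistability. So the Harder--Narasimhan slopes of
$\mathrm{Sym}^j\Omega_X$ are the numbers $-\sum_i\alpha_i\mu_i$, for
$\alpha\in\mathbb Z_{\ge0}^n$ with $|\alpha|=j$. The degree of a subsheaf
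of rank $r_j$ is at most the sum of the $r_j$ largest slopes. Thus there
is a set $\mathcal A_j$ of $r_j$ distinct such multi-indices with
\[
\deg\mathcal G_j\le r_jkL^n-\sum_{\alpha\in\mathcal A_j}\sum_i\alpha_i\mu_i .
\]
The set $\mathcal A=\bigcup_j\mathcal A_j$ has $N_k$ elements. Summing
over $j$ and using \eqref{slopes}, we obtain
\begin{equation}\label{sum}
nL^n\ \ge\ L^n\cdot\frac{1}{kN_k}\sum_{\alpha\in\mathcal A}|\alpha|
\ +\ d\cdot\frac{1}{kN_k}\sum_{\alpha\in\mathcal A}\alpha_n .
\end{equation}
By \eqref{limit}, the first average tends to $\sigma(X,L)$.

To bound the second, put $c=L^n/(2\,n!\,\tau^{n-1})$. All coordinates of
elements of $\mathcal A$ are at most $\tau k$. So the number of
$\alpha\in\mathcal A$ with $\alpha_n<ck$ is at most
\[
(ck+1)(\tau k+1)^{n-1}=\bigl(\tfrac12+o(1)\bigr)N_k .
\]
Hence the second average is at least $c/2-o(1)$. In the limit,
\eqref{sum} gives $L^n(n-\sigma(X,L))\ge cd/2$, which is the assertion.
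\end{proof}

\begin{proof}[Proof of Theorem~\ref{DG}]
(1) The inequality follows from Proposition~\ref{defect}. If equality
holds, the same proposition gives
$\int_X(\Ric(\omega)-\omega)\wedge\omega^{n-1}=0$. The form
$\Ric(\omega)-\omega$ is semipositive, so it vanishes. Then $L=-K_X$, and
$X$ is K-semistable by Theorems~\ref{ricci} and~\ref{val}. By
Theorem~\ref{main}(1), $X$ is Hermitian symmetric. The metric $\omega$ is
symmetric, by the uniqueness of K\"ahler--Einstein metrics up to
automorphisms \cite{BM}. The converse is contained in
Theorem~\ref{main}(1).

(2) Suppose that $\sigma(X,L)>n-\epsilon$, where $0<\epsilon\le1/2$. By
the approximation used above, we may assume that $L$ is rational. Then
$\delta(L)\ge1$. Propositions~\ref{volume} and~\ref{defect} give
\[
L^n\ge2^{-n},\qquad(-K_X-L)\cdot L^{n-1}<C_n\epsilon .
\]
Put $\eta=n2^nC_n\epsilon$, so that $\eta L^n>n(-K_X-L)\cdot L^{n-1}$.
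By Siu's criterion \cite[Theorem 2.2.15]{Laz}, the difference $A-B$ of
two nef classes is big if $A^n>nA^{n-1}\cdot B$. So the class
$\eta L-(-K_X-L)$ is big. We may therefore apply \eqref{compare} with
$L_1=L$ and $L_2=-K_X$, and we get
\[
\delta(-K_X)\ge(1+\eta)^{-n-1},\qquad
\sigma(X)\ge(1+\eta)^{-n}(n-\epsilon).
\]
Take $\epsilon$ small, depending only on $n$. The first inequality and
Theorem~\ref{finite} then force $\delta(-K_X)\ge1$, so $X$ is
K-semistable. The second gives $\sigma(X)>n-\varepsilon_n$. By
Theorem~\ref{AG}, $X$ is a Hermitian symmetric space.
\end{proof}

\begin{Rem}\label{example}
Equality at a special point does not suffice. Let $S$ be the del Pezzo
surface of degree $6$, which is K\"ahler--Einstein. Its anticanonical
polygon is centrally symmetric. So the weight computation in the proof of
Theorem~\ref{crit.rough} gives $s_{-K_S}(x)=2$ at the six torus fixed
points. At a general point, $\vol(-K_S-tE_x)$ equals $6-t^2$ for
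$0\le t\le2$, and $2(3-t)^2$ for $2\le t\le3$. In the second range the
three conics through $x$ form the negative part. Hence $\sigma(S)=5/3$.

By \eqref{limit}, $\sigma$ is additive for products. So
$\sigma(S\times\mathbb P^{n-2})=n-1/3$, and $\varepsilon_n\le1/3$ for all
$n\ge2$.
\end{Rem}

\section{For future}

\begin{Ques}
What are the optimal values of $\varepsilon_n$ and $\varepsilon'_n$?
\end{Ques}

Propositions~\ref{volume} and~\ref{defect} are explicit. Effectivity is
lost only through the boundedness theorems, Theorem~\ref{finite} and
Proposition~\ref{acc}.

\begin{Ques}
Which K-semistable varieties are covered by positive dimensional centres
of critical divisors?
\end{Ques}

The product of a rational homogeneous space with any K-semistable
$\mathbb Q$-Fano variety is an example. The proof of Theorem~\ref{crit}
does not apply as it stands, since $G^\circ\cdot\mathbb P(V_{\max}(\mu))$
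need no longer be a single orbit.

\begin{Ques}
Let $X$ be a K\"ahler--Einstein Fano manifold with nef tangent bundle.
Is a general point of $X$ the centre of a critical divisor?
\end{Ques}

By Theorem~\ref{crit.rough}, a positive answer is equivalent to the
Campana--Peternell conjecture for K\"ahler--Einstein manifolds.

\end{document}
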